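\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\bB}{\mathbf B}
\newcommand{\wto}{\rightharpoonup}

\begin{document}
\title{Asymptotically flat time machines without matter}
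\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth vacuum initial data on $\RM^3$, equal to Schwarzschild data outside a compact set, which produce a time machine in the sense of Ori: closed null geodesics appear on the boundary of the domain of dependence of a compact region, and a vacuum extension across this boundary has closed timelike curves. Ori's models need an envelope of matter around a vacuum core. We show that the matter can be traded for gravitational waves. More generally, vacuum data on a compact domain with connected complement extend to vacuum data on $\RM^3$ with a Schwarzschild end as soon as one outward null expansion of the boundary is positive. No smallness, symmetry or genericity is assumed. The positive energy theorem shows that the boundary condition cannot be omitted.
\end{abstract}

\maketitle

\section*{Introduction}

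Many solutions of the Einstein equations contain closed timelike curves. The time machine problem asks whether such curves can be \emph{produced}, in an isolated system, from regular initial data prepared in a bounded region. Ori gave a precise form to this question and found two models with trivial initial topology \cite{ori05,ori07}. In both, causality breaks down inside a vacuum core, which is a solid torus, and the core is joined to the asymptotically flat region through an envelope of matter. In the second model this matter is dust of positive density.

The purpose of this paper is to show that gravity alone is enough: the envelope can be made of vacuum. Since the evolution of the core does not depend on what surrounds it, this is a question on the constraint equations. One has to extend a given solution, which is far from flat and has Killing fields, to the whole of $\RM^3$. We solve this extension problem for a large class of data. We first extend them with matter satisfying the dominant energy condition, which is elementary, and we then replace the matter by waves of high frequency, without touching the core or the exterior. The second step is short because, in suitable variables, the constraint equations are semilinear and have a principal part with constant coefficients.

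\section{Initial data, time machines, and Ori's models}\label{sec:ori}

All data are smooth, and spacetimes are Hausdorff and time-oriented. An \emph{initial data set} on a $3$-manifold is a pair $(g,k)$ made of a Riemannian metric and a symmetric $2$-tensor. Its energy and momentum densities are
\[
\mu=\tfrac12\left(\Scal_g+(\tr k)^2-|k|^2\right),\qquad J=\diver k-d\tr k .
\]
The data are \emph{vacuum} if $\mu=0$ and $J=0$. They satisfy the \emph{dominant energy condition} if $\mu\geq|J|_g$. In a spacetime, $k$ is the second fundamental form for the future unit normal, with the sign that is positive for expansion. If $\Sigma$ is a surface with unit normal $\nu$, we write $H=\diver_\Sigma\nu$ and $P=\tr_\Sigma k$. Thus $H+P$ and $H-P$ are the expansions of the future and past null normals on the side of $\nu$.

\begin{defi}
Initial data on $\RM^3$ have a \emph{Schwarzschild end} if, outside a compact set,
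\[
g=\left(1-\tfrac{2m}{r}\right)^{-1}dr^2+r^2g_{S^2},\qquad k=0
\]
for some $m>0$. Such data are complete and asymptotically flat.
\end{defi}

\begin{defi}\label{def:tm}
A spacetime $\widehat\cM$ is a \emph{time machine} for initial data $(g,k)$ on $\RM^3$ if
\begin{enumerate}[label=(\roman*)]
\item $\widehat\cM$ contains $\RM^3$ as an acausal hypersurface with induced data $(g,k)$;
\item $\widehat\cM$ contains closed timelike curves;
\item\label{item:compact} there is a compact set $\Omega\subset\RM^3$, the \emph{core}, such that the closure of its future domain of dependence $D^+(\Omega)$ contains a closed causal curve.
\end{enumerate}
\end{defi}

Condition \ref{item:compact} is Ori's criterion \cite{ori05,ori07}. It expresses that the violation of causality is brought about by a bounded part of the data, and it excludes the closed timelike curves of the extended Kerr solution. It does not require the Cauchy horizon to be compactly generated, a property which Hawking showed to be incompatible with the weak energy condition when the initial surface is noncompact \cite{hawking}.

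The core in \cite{ori05} is locally a plane wave. The core in \cite{ori07} is a piece of the pseudo-Schwarzschild solution, and is surrounded by dust. A further model, built on a vacuum travelling wave, has recently been proposed by Xavier \cite{xavier}. We know of no earlier proof that Definition \ref{def:tm} can be met with asymptotically flat data which are vacuum on all of $\RM^3$.

The usual gluing theorems do not apply directly. The method of Corvino and Schoen \cite{corvino-schoen} and of Chru\'sciel and Delay \cite{chrusciel-delay} joins solutions which are close to each other. The localized connected sums of Chru\'sciel, Isenberg and Pollack \cite{cip} can attach an asymptotically flat end to a closed vacuum universe, provided that there are no Killing initial data near the gluing points, but they do not extend data across a boundary. The extension problem itself goes back to Bartnik \cite{bartnik}, and was solved by Czimek \cite{czimek} for small maximal vacuum data on a ball.

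Our proof borrows several ideas. That waves of high frequency behave like null dust is the subject of Burnett's conjectures \cite{burnett}; see Huneau and Luk \cite{huneau-luk}, Luk and Rodnianski \cite{luk-rodnianski}, and Touati \cite{touati} for the constraint equations near flat data. The use of such waves to remove the finite-dimensional obstructions to gluing is due to Czimek and Rodnianski \cite{czimek-rodnianski}. Mao, Oh and Tao \cite{mot} gave a spacelike version of their result, based on operators of Bogovski\u{\i} type. These last two works, which concern data close to flat ones, are the closest to ours. Localized plane waves are used here as in De Lellis and Sz\'ekelyhidi \cite{dls}.

Section \ref{sec:setting} introduces the variables and the waves. The main results are stated in Section \ref{sec:main}, where the envelope of matter is also constructed. Section \ref{sec:waves} removes the matter. Section \ref{sec:appli} treats Ori's two cores, and gives an example of data which cannot be extended.

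\section{General setting}\label{sec:setting}

We work in the standard coordinates of $\RM^3$ and describe initial data by the pair $w=(G,\pi)$ of symmetric matrices
\[
G^{ij}=(\det g)\,g^{ij},\qquad \pi^{ij}=k^{ij}-(\tr k)\,g^{ij}.
\]
As $\det G=(\det g)^2$, the map $g\mapsto G$ is a diffeomorphism of the cone of positive definite matrices, and $w$ determines $(g,k)$. We write $\dot w=(\partial G,\pi)$. Up to terms which are quadratic in $\partial g$, both $(\det g)\Scal_g$ and $-\partial_i\partial_jG^{ij}$ are equal to
\[
(\det g)\left(g^{ik}g^{jl}-g^{ij}g^{kl}\right)\partial_i\partial_jg_{kl}.
\]
Moreover, $J^i=\nabla_j\pi^{ij}$ differs from $\partial_j\pi^{ij}$ by terms which are bilinear in $\partial g$ and $\pi$. The $\RM^4$-valued constraint map $\Phi(w)=\left(2(\det g)\mu,\,J^i\right)$ therefore reads
\begin{equation}\label{eq:semilinear}
\Phi(w)=Dw+Q_G(\dot w,\dot w),\qquad Dw=\left(-\partial_i\partial_jG^{ij},\ \partial_j\pi^{ij}\right),
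\end{equation}
where $Q_G$ is a symmetric bilinear map depending smoothly on the value of $G$. We also regard $Q_G$ as a linear map on the tensor square of the space of values of $\dot w$. The dominant energy condition says that $\Phi(w)$ lies at each point in the convex cone
\[
\cC_G=\left\{\left(2(\det g)\mu,\,J\right)\ :\ \mu\geq|J|_g\right\}\subset\RM^4 .
\]

In the rest of this section, $U$ is a bounded connected open subset of $\RM^3$ with smooth boundary. Elements of $W^{m,4}_0(U)$ are extended by zero, and $W^{0,4}_0=L^4$. We use the following result of Bogovski\u{\i} \cite{bogovskii}, see also \cite{costabel-mcintosh}: \emph{there is a linear operator $\bB$, bounded from $W_0^{m,4}(U)$ to $W_0^{m+1,4}(U,\RM^3)$ for every integer $m\geq0$, such that $\partial_i(\bB f)^i=f$ whenever $\int_Uf=0$.} It provides a right inverse of $D$ up to finite rank, of the kind used in \cite{mot}.

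\begin{lemm}\label{lem:inverse}
There are a linear operator $S$, bounded from $W_0^{m,4}(U,\RM^4)$ to $W_0^{m+2,4}\times W_0^{m+1,4}$ for every $m\geq0$, and a bounded operator $\Pi$ of finite rank on $L^4(U,\RM^4)$ with values in $C_c^\infty(U,\RM^4)$, such that $DS=\mathrm{Id}-\Pi$.
\end{lemm}

\begin{proof}
Assume first that $f=(f^0,f^i)$ is such that $f^0$ is orthogonal to the affine functions and $(f^i)$ to the Euclidean Killing fields. The field $v=\bB f^0$ satisfies $\int v^i=-\int x^if^0=0$, so that
\[
G^{ij}=-\tfrac12\left((\bB v^i)^j+(\bB v^j)^i\right)
\]
solves $-\partial_i\partial_jG^{ij}=f^0$. Let $T^{ij}=(\bB f^i)^j$. Since $\int T^{ij}=-\int x^jf^i$ is symmetric in $i,j$, the skew part $A^{ij}$ of $T^{ij}$ has zero mean. Put $C^{ijk}=(\bB A^{ij})^k$ and
\[
\pi^{ij}=T^{ij}-\partial_k\left(C^{ijk}-C^{ikj}-C^{jki}\right).
\]
The bracket is skew in $j,k$, hence $\partial_j\pi^{ij}=f^i$. The skew part of $\pi^{ij}$ is $A^{ij}-\partial_kC^{ijk}=0$. In general, we choose $\Pi$ of rank ten so that $f-\Pi f$ satisfies the ten orthogonality conditions, and apply this construction to $f-\Pi f$.
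\end{proof}

We now evaluate the quadratic term on a gravitational wave. Let $g$ be a scalar product on $\RM^3$, $\xi$ a covector of unit length for $g$, and $n$ the dual vector. Let $e^{ij}$ be symmetric and trace-free for $g$, with $e^{ij}\xi_j=0$. We set
\[
V(\xi,e)=\left(-2(\det g)\,\xi\otimes e,\ e\right).
\]

\begin{lemm}\label{lem:null}
If $V=V(\xi,e)$, then $Q_G(V,V)=-|e|_g^2\,\left(2\det g,\ n\right)$.
\end{lemm}

\begin{proof}
Each term of \eqref{eq:semilinear} is covariant under linear changes of coordinates. We may thus assume that $g=\delta$, $\xi=dx_1$ and $e=\operatorname{diag}(0,a,-a)$. Consider the data
\[
g=dx_1^2+e^{2ax_1}dx_2^2+e^{-2ax_1}dx_3^2,\qquad k=\tfrac12\partial_1g .
\]
They satisfy $Dw=0$, and $\dot w=V$ at the origin. One has $\Scal_g=-2a^2$, $\tr k=0$, $|k|^2=2a^2$ and $\diver k=-2a^2dx_1$. Hence $\mu=-|e|^2$ and $J=-|e|^2\xi$.
\end{proof}

A wave thus cancels a null vector of $\cC_G$, and these vectors generate the cone. Below, $\wto$ denotes weak-$*$ convergence in $L^\infty(U)$.

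\begin{lemm}\label{lem:waves}
Let $G_0$ be continuous and positive definite on $\overline U$, and let $m^0,\dots,m^4$ be continuous maps on $\overline U$ with $m^A(x)\in\cC_{G_0(x)}$ for all $x$. There are sequences $\omega_N^A=(\gamma^A_N,p_N^A)$, smooth and compactly supported in $U$, such that
\begin{enumerate}[label=(\roman*)]
\item $D\omega^A_N=0$, and $\omega_N^0,\dots,\omega_N^4$ have disjoint supports;
\item $\gamma_N^A\to0$ uniformly, $\dot\omega_N^A$ is uniformly bounded, and $\dot\omega_N^A\wto0$ as $N\to\infty$;
\item $\dot\omega_N^A\otimes\dot\omega_N^A\wto T^A$ for some $T^A\in L^\infty(U)$ with $Q_{G_0}(T^A)=-m^A$.
\end{enumerate}
\end{lemm}

\begin{proof}
For constant $g$, $\xi$, $e$ as above and a function $\phi$, let
\[
(E\phi)^{ij}=\left(e^{ij}n^kn^l+e^{kl}n^in^j-e^{il}n^kn^j-e^{kj}n^in^l\right)\partial_k\partial_l\phi .
\]
This matrix is symmetric. The bracket is skew in $j,l$, so $\partial_j(E\phi)^{ij}=0$, and its contraction with $\xi_k\xi_l$ is $e^{ij}$. Given $\chi\in C_c^\infty(U)$ and $\lambda>0$, set $u=\xi_ix^i$ and
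\begin{equation}\label{eq:wave}
\omega=(\gamma,p)=\left(2(\det g)\lambda^{-3}E(\chi\sin\lambda u),\ -\lambda^{-2}E(\chi\cos\lambda u)\right).
\end{equation}
Then $D\omega=0$ and, as $\lambda\to\infty$,
\[
\gamma=O(\lambda^{-1}),\qquad \dot\omega=\chi\cos(\lambda u)\,V(\xi,e)+O(\lambda^{-1}).
\]

Consider the cubes of a grid of size $1/N$ which are contained in $U$. In such a cube, freeze $G_0$ and $m^A=(2(\det g)\mu,J)$ at the center. Choose a unit vector $n$ with $J=|J|n$, its dual covector $\xi$, and matrices $e_\pm$ as above with $|e_\pm|^2=\frac12(\mu\pm|J|)$. By Lemma \ref{lem:null}, the elements $V^{A}_\pm=V(\pm\xi,e_\pm)$ satisfy, at the center,
\[
Q_{G_0}(V_+^A,V_+^A)+Q_{G_0}(V_-^A,V_-^A)=-m^A .
\]
They are bounded independently of the cube and of $N$.

Cut the cube into ten equal slabs, one for each $V^A_\pm$. In the interior of each slab, place the corresponding wave \eqref{eq:wave}, where $0\leq\chi\leq\sqrt{20}$ and $\chi=\sqrt{20}$ outside a fraction $1/N$ of the slab. Take $\lambda$ so large that the terms $O(\lambda^{-1})$ are at most $1/N$, and that the means over the cube of $\chi\cos\lambda u$ and of $\chi^2\cos^2\lambda u$ are $O(1/N)$ and $1+O(1/N)$ respectively. Let $\omega^A_N$ be the sum of all the waves with index $A$.

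On each cube, the means of $\dot\omega_N^A$ and of $Q_{G_0}(\dot\omega_N^A,\dot\omega_N^A)+m^A$ tend to zero, uniformly with respect to the cube. These two sequences are bounded, so they converge weakly to zero. It remains to extract a subsequence along which the bounded tensors $\dot\omega_N^A\otimes\dot\omega_N^A$ converge weakly.
\end{proof}

\section{Main statements}\label{sec:main}

Our answer to the time machine problem is the following.

\begin{theo}\label{theo:tm}
There exist vacuum initial data on $\RM^3$ with a Schwarzschild end whose maximal globally hyperbolic development has a smooth vacuum extension which is a time machine. The core is a solid torus, and may be any smoothly embedded solid torus of $\RM^3$.
\end{theo}

It will be deduced in Section \ref{sec:appli} from an extension theorem.

\begin{theo}\label{theo:extension}
Let $\Omega\subset\RM^3$ be a compact domain with smooth boundary and connected complement, and let $(g,k)$ be vacuum initial data on a neighbourhood of $\Omega$. Assume that, for the outward normal, either $H+P>0$ on $\partial\Omega$, or $H-P>0$ on $\partial\Omega$. Then there are vacuum initial data on $\RM^3$ with a Schwarzschild end which coincide with $(g,k)$ on $\Omega$.
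\end{theo}

The analytic content is the next result, which says that matter can be removed with no effect on the surrounding vacuum.

\begin{theo}\label{theo:removal}
Let $U\subset\RM^3$ be a bounded connected open set with smooth boundary. Let $(g_0,k_0)$ be initial data on a neighbourhood of $\overline U$ which are vacuum outside $U$, and which satisfy $\mu\geq|J|$ in $U$, with strict inequality at one point at least. Then there are vacuum initial data $(g,k)$ on the same neighbourhood which coincide with $(g_0,k_0)$ outside $U$. The metric $g$ can be taken arbitrarily close to $g_0$ in the uniform norm.
\end{theo}

Theorem \ref{theo:removal} is proved in the next section. Here we show how it implies Theorem \ref{theo:extension}. The task is to build an envelope of matter.

\begin{lemm}\label{lem:envelope}
Let $(g,k)$ be vacuum data near a closed surface $\Sigma$, with $H+P>0$ for a unit normal $\nu$. Attach on the side of $\nu$ a compact $3$-manifold $W$ with $\partial W=\Sigma\sqcup\Sigma'$, where $\Sigma'$ may be empty. Then the data on the other side of $\Sigma$ extend smoothly to $W$, with $\mu>|J|$ on $W\setminus\Sigma$. Near $\Sigma'$, the metric may be prescribed, and $k=\tau g$ for some constant $\tau>0$.
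\end{lemm}

\begin{proof}
We first reach a surface on which $P>|H|$. Write $g=ds^2+h_s$ in a collar, with $\Sigma=\{s=0\}$ and $\nu=\partial_s$. For functions $a(s)$ and $b(s)$, consider
\[
\tilde g=ds^2+e^{2a}h_s,\qquad \tilde k=k+b\,e^{2a}h_s .
\]
The level sets of $s$ have $\tilde H=H+2a'$ and $\tilde P=e^{-2a}P+2b$. Since $(g,k)$ is vacuum, the Gauss and Codazzi equations give
\[
\tilde\mu=-2a''+O(|a|+|a'|+|b|),\qquad \tilde J=-2b'\,ds+O(|a|+|a'|+|b|)
\]
as long as $a$, $a'$ and $b$ stay bounded. Fix $0<\epsilon<\min_\Sigma(H+P)$ and $M>\epsilon$ with $M>\max_\Sigma(H-P)$. Let $\chi(s)=\exp(1/\delta-1/s)$ for $s>0$ and $\chi(s)=0$ for $s\leq0$, and take
\[
a(0)=0,\qquad a'=-\tfrac14(M+\epsilon)\chi,\qquad b=\tfrac14(M-\epsilon)\chi .
\]
For $0<s\leq\delta$ and a constant $C$ independent of $\delta$,
\[
\tilde\mu-|\tilde J|\geq\epsilon\chi'-C\chi\geq(\epsilon\delta^{-2}-C)\chi .
\]
At $s=\delta$, one has
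\[
\tilde H+\tilde P=(H+P)|_\Sigma-\epsilon+O(\delta),\qquad \tilde H-\tilde P=(H-P)|_\Sigma-M+O(\delta).
\]
If $\delta$ is small, there are therefore $\delta'>\delta$ and $\eta>0$ such that $\tilde\mu>|\tilde J|$ for $0<s\leq\delta'$, and $\tilde P-|\tilde H|\geq\eta$ for $\delta\leq s\leq\delta'$.

Extend $(\tilde g,\tilde k)$ arbitrarily from $\{s\leq\delta'\}$ to $W$, with the prescribed metric and $\tilde k=0$ near $\Sigma'$, and drop the tildes. We now keep $g$ and replace $k$ by
\[
\hat k=k+\beta\,g+c\,ds^2,
\]
where $\beta,c\geq0$ are functions of $s$ in the collar, $c$ is supported in $(\delta,\delta')$, and $\beta$ is constant beyond the collar. A direct computation gives
\[
\hat\mu=\mu+2\beta\tr k+3\beta^2+c(P+2\beta),\qquad \hat J=J+(cH-2\beta')\,ds,
\]
so that
\[
\hat\mu-|\hat J|\geq\mu-|J|+2\beta\tr k+3\beta^2+\eta c-2|\beta'| .
\]
Choose $\tau>0$ such that $\mu-|J|+2\tau\tr k+3\tau^2>0$ on $W$. Let $\beta$ increase from $0$ to $\tau$ on a compact subinterval of $(\delta,\delta')$, and take $c$ large enough on this subinterval. Then $\hat\mu>|\hat J|$ on $W\setminus\Sigma$.
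\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:extension}]
Replacing $k$ by $-k$ if necessary, we may assume that $H+P>0$. Choose an open ball $B_R$ containing $\Omega$. Apply Lemma \ref{lem:envelope} to the closure of $B_R\setminus\Omega$, with the Euclidean metric near $\partial B_R$. For $r\geq R$, keep the Euclidean metric and set
\[
k=v'\,dr^2+rv\,g_{S^2},\qquad v=\sqrt{2m(r)/r}.
\]
These data have $J=0$ and $\mu=2m'(r)/r^2$. We take $m(r)$ nondecreasing, equal to $\tau^2r^3/2$ near $R$, so that $k=\tau g$ there, and equal to a constant $m$ for $r\geq R+1$.

For $r\geq R+1$, the data are those of a slice $\{t=0\}$ of the Schwarzschild metric $-dt^2+(dr-v\,dt)^2+r^2g_{S^2}$. Where $r>2m$, this slice is given in terms of the static time $t_S$ by $dt_S/dr=v/(1-v^2)$. A radial graph is spacelike when $|dt_S/dr|<1/(1-v^2)$. We may thus multiply the slope by a cutoff function, in the region $r>\max(R+2,3m)$, and obtain a spacelike slice on which $t_S$ is eventually constant.

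We now have data on $\RM^3$ with a Schwarzschild end. They satisfy the hypotheses of Theorem \ref{theo:removal} on the connected open set $U=B_{R+1}\setminus\Omega$, and this theorem ends the proof.
\end{proof}

\section{Replacing matter by waves}\label{sec:waves}

This section contains the proof of Theorem \ref{theo:removal}. Let $w_0=(G_0,\pi_0)$ correspond to $(g_0,k_0)$, and let $m=\Phi(w_0)$.

\subsection*{The averaged equation}
At some point $x_0\in U$, the vector $m(x_0)$ is interior to $\cC_{G_0(x_0)}$. Choose a basis $\nu^1,\dots,\nu^4$ of $\RM^4$ made of vectors close to $m(x_0)/5$. For $x$ in a small ball around $x_0$, the vectors $\nu^A$ and $m(x)-\sum\nu^A$ belong to $\cC_{G_0(x)}$. Let $0\leq\zeta\leq1$ be a cutoff function supported in this ball and equal to $1$ on a smaller ball $B$. We set
\[
m^A=\zeta\nu^A\quad(1\leq A\leq4),\qquad m^0=m-\sum_{A=1}^4m^A .
\]
By convexity, these five maps take their values in $\cC_{G_0}$. Let $\omega^A_N$ and $T^A$ be given by Lemma \ref{lem:waves}.

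Let $X$ be the Banach space of pairs $w=(G,\pi)$ of class $C^1\times C^0$ on $\RM^3$ which vanish outside $U$. The space $Y=W_0^{2,4}\times W_0^{1,4}$ embeds compactly into $X$. Our unknown is $z=(w,\varphi)$, where $w\in X$ is small and $\varphi=(\varphi_1,\dots,\varphi_4)\in C_c^\infty(B,\RM^4)$ modulates the amplitudes of the waves. With the convention $\varphi_0=0$, we look for a solution of the form
\[
w_N=(G_N,\pi_N)=w_0+w+\sum_{A=0}^4(1+\varphi_A)\,\omega_N^A .
\]
By \eqref{eq:semilinear}, $\Phi(w_N)=Dw+F_N(z)$, where
\[
F_N(z)=Dw_0+\sum_AD(\varphi_A\omega_N^A)+Q_{G_N}(\dot w_N,\dot w_N)
\]
is a continuous function which vanishes outside $U$. Its averaged version is
\[
F(z)=Dw_0+Q_{G_0+G}(\dot w_0+\dot w,\dot w_0+\dot w)+\sum_A(1+\varphi_A)^2\,Q_{G_0+G}(T^A).
\]
Note that $F(0)=m-\sum m^A=0$.

\begin{lemm}\label{lem:average}
Let $\cE$ be a finite-dimensional subspace of $C_c^\infty(B,\RM^4)$. On a small closed ball of $X\times\cE$ centered at $0$, the map $F$ is of class $C^2$ with values in $L^\infty(U)$, and the maps $F_N$ are, for $N$ large, continuous and uniformly bounded with values in $L^\infty(U)$. If $z_N\to z$ in this ball, possibly along a subsequence, then $F_N(z_N)\wto F(z)$.
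\end{lemm}

\begin{proof}
On a small ball and for $N$ large, the matrices $G_0+G$ and $G_N$ stay in a compact set of positive definite matrices. Since $D\omega_N^A=0$, the term $D(\varphi_A\omega^A_N)$ is a combination of $\gamma_N^A$ and $\dot\omega_N^A$ whose coefficients are derivatives of $\varphi_A$. It is thus bounded and converges weakly to $0$. The regularity and the bounds follow.

If $z_N\to z=(w,\varphi)$, the data $w_N$ built from $z_N$ satisfy, uniformly on $U$,
\[
G_N=G_0+G+o(1),\qquad \dot w_N=\dot w_0+\dot w+\sum_A(1+\varphi_A)\dot\omega_N^A+o(1).
\]
In the expansion of $Q_{G_N}(\dot w_N,\dot w_N)$, the terms which are linear in the waves converge weakly to $0$, and the products of waves with different indices vanish. The remaining terms converge by Lemma \ref{lem:waves}.
\end{proof}

\subsection*{The linearized equation}
Let $dF_0$ be the differential of $F$ at $0$, and let $Lz=Dw+dF_0(z)$. Explicitly,
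\[
L(w,\varphi)=Dw+2Q_{G_0}(\dot w_0,\dot w)+b\cdot G-2\sum_{A=1}^4\varphi_A\nu^A,
\]
where the coefficient $b$ is in $L^\infty(U)$. The last term is the reason why no assumption on Killing initial data is needed.

\begin{lemm}\label{lem:linear}
There are a finite-dimensional space $\cE\subset C_c^\infty(B,\RM^4)$, a finite-dimensional space $\cF$ of smooth pairs compactly supported in $U$, and a bounded operator $\cA:L^4(U,\RM^4)\to Y\times\cE$, such that $L\cA=\mathrm{Id}$ and the first component of $\cA$ takes its values in $S(L^4)+\cF$.
\end{lemm}

\begin{proof}
We claim that the images by $L$ of the smooth compactly supported $(w,\varphi)$ are dense in $L^4$. Let $\ell=(\ell_0,\ell_i)\in L^{4/3}(U,\RM^4)$ annihilate them. Varying $\varphi$ shows that $\ell=0$ on $B$. Varying $\pi$ shows that $\varepsilon_{ij}=\frac12(\partial_i\ell_j+\partial_j\ell_i)$ is a linear function of $\ell$ with smooth coefficients. Varying $G$ shows that $\partial_i\partial_j\ell_0$ is a combination of $\partial\ell$ with smooth coefficients and of $\ell$ with bounded coefficients. As
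\[
\partial_i\partial_j\ell_k=\partial_i\varepsilon_{jk}+\partial_j\varepsilon_{ik}-\partial_k\varepsilon_{ij},
\]
the full Hessian of $\ell$ satisfies, in the sense of distributions,
\begin{equation}\label{eq:finite-type}
\partial^2\ell=a_1\cdot\partial\ell+a_0\cdot\ell,
\end{equation}
with $a_1$ smooth and $a_0$ bounded. The trace of \eqref{eq:finite-type} is an elliptic system with principal part the Laplacian, so $\ell\in L^q_{loc}$ implies $\ell\in W^{2,q}_{loc}$ for $1<q<\infty$. By iteration, $\ell$ is of class $C^1$. Then \eqref{eq:finite-type} shows that $u=(\ell,\partial\ell)$ is locally Lipschitz, with $|\partial u|\leq C|u|$ almost everywhere. Since $u$ vanishes on $B$ and $U$ is connected, Gr\"onwall's lemma gives $\ell=0$. This proves the claim.

By Lemma \ref{lem:inverse} and the compactness of $Y\subset X$, the operator $f\mapsto L(Sf,0)$ is a compact perturbation of the identity of $L^4$. Its range is closed and has finite codimension. By the claim, one can choose $\cE$ and $\cF$ so that
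\[
(f,w',\varphi)\in L^4\times\cF\times\cE\ \longmapsto\ L(Sf+w',\varphi)\in L^4
\]
is onto. This operator is Fredholm, so it has a bounded right inverse, which yields $\cA$.
\end{proof}

\subsection*{Existence and smoothness of the solution}
Define, near the origin of $X\times\cE$,
\[
\Psi_N(z)=-\cA\left(F_N(z)-dF_0(z)\right),\qquad \Psi(z)=-\cA\left(F(z)-dF_0(z)\right).
\]
A fixed point $z$ of $\Psi_N$ lies in $Y\times\cE$ and satisfies $Lz=dF_0(z)-F_N(z)$, that is, $\Phi(w_N)=0$.

Since $F(0)=0$, one has $\|\Psi(z)\|\leq C\|z\|^2$ near $0$. Fix $\delta>0$, as small as we wish, such that $\|\Psi(z)\|\leq\delta/2$ for $\|z\|\leq\delta$. The operator $\cA$ is compact from $L^4$ to $X\times\cE$. By Lemma \ref{lem:average}, the images of the ball $\{\|z\|\leq\delta\}$ by the maps $\Psi_N$ therefore lie in one compact convex set containing $0$. Let $\cK$ be the intersection of this set with the ball.

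A compact operator turns weak convergence into norm convergence. Lemma \ref{lem:average} thus shows that $\Psi_N(z_N)\to\Psi(z)$ whenever $z_N\to z$ in $\cK$, along any subsequence. As $\cK$ is compact and $\Psi$ is continuous, $\Psi_N\to\Psi$ uniformly on $\cK$. Hence $\Psi_N(\cK)\subset\cK$ for $N$ large, and Schauder's theorem provides a fixed point $z=(w,\varphi)$ of $\Psi_N$.

It remains to see that $w$ is smooth across $\partial U$ as well as inside $U$. Write $w=Sf+w'$, with $f\in L^4$ and $w'\in\cF$. The equation $Dw+F_N(z)=0$ becomes
\begin{equation}\label{eq:bootstrap}
f=\Pi f-Dw'-F_N(z).
\end{equation}
Assume that $f\in W_0^{j,4}(U)$ for some $j\geq0$. Then $G$ and $\dot w$ belong to $W^{j+1,4}(\RM^3)$. This space is an algebra of bounded functions, and is locally stable under composition with smooth maps. Therefore $F_N(z)$ is of class $W^{j+1,4}$ near $\overline U$. It vanishes outside $U$, so it belongs to $W_0^{j+1,4}(U)$, and so does $f$ by \eqref{eq:bootstrap}. By induction, $w$ is smooth on $\RM^3$.

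The data $w_N$ are thus smooth, vacuum, and equal to $w_0$ outside $U$. Finally, $G_N-G_0$ is uniformly small if $\delta$ is small and $N$ is large. This proves Theorem \ref{theo:removal}.\qed

\section{Examples of applications}\label{sec:appli}

\subsection{The pseudo-Schwarzschild core}
We prove Theorem \ref{theo:tm} with the core of \cite{ori07}. Let $\sigma$ be the metric of the hyperbolic plane $\mathbb H^2$, and $\theta$ the distance to a base point. On $S^1\times(0,\infty)\times\mathbb H^2$, with coordinates $(v,r,p)$, the metric
\[
\mathbf g=f\,dv^2+2\,dv\,dr+r^2\sigma,\qquad f=1-\frac1r,
\]
is Ricci-flat. We orient time by the null vector $-\partial_r$. The circles on which $r$ and $p$ are constant are timelike for $r<1$. For $r=1$ they generate a null hypersurface, and so are closed null geodesics.

A future-directed causal curve satisfies $v'\geq0$ and $fv'^2+2v'r'+r^2|p'|^2\leq0$. Hence $r'\leq0$ where $r\geq1$, and, where $r>1$,
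\begin{equation}\label{eq:causal}
r'<0,\qquad v'\leq\frac{2|r'|}{f},\qquad |p'|\leq\frac{|r'|}{\sqrt{r(r-1)}} .
\end{equation}

The slice $\{r=2\}$ has the metric $\frac12dv^2+4\sigma$. The eigenvalues of $k$ are $-\frac1{4\sqrt2}$ along the circle and $-\frac1{2\sqrt2}$ along $\mathbb H^2$. On the boundary of the solid torus
\[
\Omega=\{r=2,\ \theta\leq4\},
\]
one has $H=\frac12\coth4>0$ and $P<0$, so that $H-P>0$. Identify $\Omega$ with any smoothly embedded solid torus of $\RM^3$; its complement is connected. Theorem \ref{theo:extension} extends the data on $\Omega$ to vacuum data on $\RM^3$ with a Schwarzschild end. Let $\cM$ be their maximal globally hyperbolic development.

Set $\eta(r)=\int_r^2ds/\sqrt{s(s-1)}$, so that $\eta(1)<2$, and
\[
\cD=\{1<r\leq2,\ \theta+\eta(r)<4\}.
\]
By \eqref{eq:causal}, every past-inextendible causal curve issued from a point of $\cD$ stays in $\cD$ until it meets the interior of $\Omega$. A globally hyperbolic vacuum development of an open subset of the data embeds isometrically into $\cM$ \cite{cbg,hawking-ellis}. We may thus regard $\cD$ as a subset of $D^+(\Omega)\subset\cM$. Let
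\[
\cW=\{\tfrac12<r<\tfrac32,\ \theta<1\},
\]
and let $\widehat\cM$ be obtained by gluing $\cW$ to $\cM$ along the open set $\cW\cap\{r>1\}$, which is contained in $\cD$.

\begin{lemm}
The manifold $\widehat\cM$ is Hausdorff.
\end{lemm}

\begin{proof}
Otherwise, some sequence $x_j$ in $\cW\cap\{r>1\}$ converges in $\cW$ to a point $x_*=(v_*,1,p_*)$, and in $\cM$ to a point $x$. Choose $x^+$ in the chronological future of $x$. By global hyperbolicity, the set $K=J^+(\RM^3)\cap J^-(x^+)$ is compact in $\cM$.

The cylinder $Z=\{1<r\leq2,\ p=p_*\}\subset\cD$ is totally geodesic. It carries two families of null geodesics, given by $dv=0$ and by $dv=-2\,dr/f$. Those of the second family wind infinitely many times around $S^1$ as $r\to1$. Any point $y\in Z$ can therefore be joined to $x_*$ by a future-directed null curve with a corner, and so lies in the chronological past of $x_*$ for $\mathbf g$. For $j$ large, $y$ is then joined to $x_j$ by a timelike curve, which lies in $\cD$. It follows that $Z\subset K$.

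Take one geodesic of each family. They are causal curves in a compact subset of a globally hyperbolic spacetime, so they have future endpoints in $\cM$. They meet infinitely often as $r\to1$, so these endpoints coincide. In a convex neighbourhood of the common endpoint we obtain two distinct geodesics meeting more than once, a contradiction.
\end{proof}

Thus $\widehat\cM$ is a smooth vacuum spacetime extending $\cM$. Since $r'\leq0$ where $r\geq1$, no future-directed causal curve passes from $\cW\cap\{r\leq1\}$ to $\cM$. Hence $\RM^3$ is acausal in $\widehat\cM$, and $\cD$ is still contained in $D^+(\Omega)$. The closure of $\cD$ contains the closed null geodesics of $\cW\cap\{r=1\}$, and $\cW\cap\{r<1\}$ is filled with closed timelike curves. This proves Theorem \ref{theo:tm}.\qed

\smallskip

Theorem \ref{theo:tm} is an existence statement, and we make no claim of stability. As always beyond a Cauchy horizon, the extension is not determined by the data. We do not claim either that the closed causal curves can be seen from infinity. In fact $\partial\Omega$ is a trapped surface, so they should be expected to lie inside a black hole.

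\subsection{The plane-wave core}
The core of \cite{ori05} can also be placed in vacuum. Its metric is
\[
\mathbf g=dx^2+dy^2-2\,dz\,dT+(f-T)\,dz^2,\qquad f=\tfrac a2(x^2-y^2),
\]
where $z$ is periodic. We take $0\leq a<\frac18$; the case $a=0$ is flat Misner space. Let $\alpha$ and $\beta$ be the smaller roots of $2\alpha^2+\alpha=a$ and $2\beta^2+\beta=-a$. Both are negative, and the function $q=\frac12(\alpha x^2+\beta y^2)$ satisfies $f-q=|dq|^2$. For $\phi=T-q$, one finds
\[
\mathbf g(\nabla\phi,\nabla\phi)=\phi,\qquad \Box\phi=1-\alpha-\beta .
\]
The hypersurface $\{\phi=0\}$ is therefore null, and its future generator $-\nabla\phi$ has expansion $1-\Box\phi=\alpha+\beta<0$.

On $\{T\leq q,\ T<0\}$ one has $f-T>0$, so $T$ is a time function there. The solid torus $\Omega=\{T=-1,\ q\geq-1\}$ is spacelike. Its future domain of dependence contains $\{-1\leq T<q\}$, whose closure contains the closed null geodesic $\{x=y=T=0\}$. Along $\partial\Omega$, the vector $-\nabla\phi$ is an inward future null normal, so that $P-H<0$. By Theorem \ref{theo:extension}, the data on $\Omega$ extend to vacuum data on $\RM^3$ with a Schwarzschild end.

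\subsection{A vacuum ball which cannot be extended}
Some condition on the boundary is necessary in Theorem \ref{theo:extension}. We use the positive energy theorem of Witten \cite{witten}, in the form proved by Parker and Taubes \cite{parker-taubes}: \emph{if complete initial data on an orientable $3$-manifold have finitely many ends, all asymptotically flat, and satisfy the dominant energy condition, then every end has nonnegative energy.}

\begin{prop}
There are vacuum data on a neighbourhood of a closed ball $\Omega\subset\RM^3$ whose restriction to $\Omega$ has no asymptotically flat extension to $\RM^3$ satisfying the dominant energy condition.
\end{prop}

\begin{proof}
Consider the Schwarzschild data of mass $-1$, with $k=0$. On the sphere $\{r=2\}$, one has $H>0$ and $P=0$ for the normal pointing towards increasing $r$. Use Lemma \ref{lem:envelope} to replace the region $\{r\geq2\}$ by a closed ball $W$, and Theorem \ref{theo:removal} to make the data vacuum on $W$. Let $\Omega=W\cup\{1\leq r\leq2\}$. This is a closed ball with boundary $\{r=1\}$.

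Suppose that an extension exists. Remove $W$ from it, and put back the region $\{r\geq2\}$. We obtain complete data with two asymptotically flat ends which satisfy the dominant energy condition. One of the ends has energy $-1$, a contradiction.
\end{proof}

\end{document}
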